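# Kato's conjecture over real quadratic fields and the scarcity of Euler systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the equivariant Tamagawa number conjecture at $s=0$ for every abelian extension of a real quadratic field, over the quotient of the integral group ring that omits only the totally even characters. No prime is inverted and no $\mu$-invariant is assumed to vanish. The starting point is recent work of Radchenko and Wheeler on Stark units. We determine the Galois action on square roots of these units, show by patching that they generate the module of Euler systems at every prime, and glue the different signatures at $2$. We also show that the Scarcity Conjecture holds for each mixed signature over a real quadratic field, but is false as stated over every number field other than $\mathbb Q$ that has a real place.

## 1 Introduction

For an abelian extension of number fields $K/k$, Kato's conjecture $\mathrm{eTNC}(\mathbb G_m)$ refines the analytic class number formula to a statement over $\mathbb Z[\mathrm{Gal}(K/k)]$. It is known for $k=\mathbb Q$ [BG, Fl]. For imaginary quadratic $k$ it is known at primes $p>3$ by work of Bullach and Burns [BB], which follows [BBDS, BH]. For totally real $k$ its minus part was proved away from $2$ by Bullach, Burns, Daoud and Seo [BBDS], and in full by Dasgupta, Kakde and Silliman [DKS].

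The philosophy of [BBDS] is that Kato's conjecture holds because Euler systems are scarce. To test it at characters whose $L$-series vanish at $0$, one needs Stark units, and these were available only over $\mathbb Q$ and imaginary quadratic fields. Radchenko and Wheeler [RW1, RW2] have now constructed them over real quadratic fields. In this article we work out what this gives for Kato's conjecture, keeping track of every prime.

**Theorem A.** *Let $K$ be a finite abelian extension of a real quadratic field $k$, with group $G$. Let $\mathfrak A_K$ be the image of $\mathbb Z[G]$ in $\prod_\chi\mathbb C$, where $\chi$ runs over the characters of $G$ that are not totally even. Then $\mathrm{eTNC}(\mathbb G_m)$ for $K/k$ holds after extending scalars to $\mathfrak A_K$.*

In particular, if the maximal totally real subfield of $K$ is abelian over $\mathbb Q$, then by [BG] the conjecture holds over the whole of $\mathbb Z[1/2][G]$.

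The Scarcity Conjecture [BBDS, §2.3] concerns a finite set of primes $\Sigma$ and a family $\mathcal X$ of abelian extensions of $k$, in each of which some archimedean place splits. It predicts that the systems on $\mathcal X$ that come both from a symmetric and from a congruence $\mathbb Z_\Sigma$-integral Euler system are exactly the $\mathbb Z_\Sigma[[G_k^{\rm ab}]]$-multiples of the Rubin–Stark system $\varepsilon_k$. Write $\Omega^V$ for the family of finite abelian extensions of $k$ that ramify at some finite place and whose set of split archimedean places is $V$.

**Theorem B.**

*(a) Let $k$ be real quadratic and let $V$ consist of one archimedean place. For every $\Sigma$, including $\Sigma=\emptyset$, the module of $\mathbb Z_\Sigma$-integral Euler systems on $\Omega^V$ is generated by $\varepsilon_k$. The Scarcity Conjecture holds for $(\Omega^V,\Sigma)$.*

*(b) Let $k\neq\mathbb Q$ be any number field with a real place. The Scarcity Conjecture is false for $\Sigma=\emptyset$ and $\mathcal X=\bigcup_{V\ne\emptyset}\Omega^V$.*

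The failure in (b) is elementary and occurs at $2$. The axioms of an Euler system do not link different signatures, whereas the integral group ring does. The same point is the main obstacle to Theorem A, since $\mathfrak A_K\otimes\mathbb Z_2$ does not split according to signature. We overcome it with a reciprocity law for the numbers
$$u(\mathfrak C)=\exp\bigl(-Z'(\mathfrak C)-\pi i\,\zeta(0,\mathfrak C)\bigr),$$
where $\mathfrak C$ is a narrow ray class and $Z'(\mathfrak C)$ is a combination of derivatives of partial zeta functions. The absolute value of $u(\mathfrak C)$ sees the characters of mixed signature, and its argument sees the totally odd ones. Numbers of this kind were studied by Kopp [Ko], and the congruence for signs that we deduce is of the type predicted by Gross [Gr].

The other ingredient is a proof, uniform in $p$, that Euler systems of mixed signature come from determinants. It uses Kolyvagin's choice of primes and Taylor–Wiles patching, in the ultrafilter form that Sweeting [Sw] applied to Kolyvagin systems. Results of this type for odd $p$, under various hypotheses, are due to Bullach and Burns [BB] and to Sakamoto and Kurihara [SK]. One should expect the $p$-part of Theorem A for $p>3$ to follow by feeding the units of [RW2] into [BB]. The substance of the present article lies in obtaining the integral statement.

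Two limitations should be stated plainly. First, we prove nothing about totally even characters, for which even Stark's conjecture is open in general. Second, Theorems A and B(a) rest on the preprints [RW1, RW2], and we use [RW2] as a black box, in the form reported by Zhang [Zh] (Theorem 3.1 below). Section 4 and Theorem B(b) are independent of both preprints.

In §2 we describe the Selmer modules that we need. In §3 we prove the reciprocity law, in §4 the result on Euler systems, and in §5 Theorems A and B.

*Notation.* Except in the proof of Theorem B(b), $k$ is real quadratic, of discriminant $d_k$, with archimedean places $v_1,v_2$. We fix $\overline{\mathbb Q}\subset\mathbb C$ inducing $v_1$, and complex conjugations $c_1,c_2\in G_k$ at $v_1,v_2$. We write $\mathcal G_K=\mathrm{Gal}(K/k)$, $G_v\subset G_k$ for a decomposition group at $v$, and $\mathrm{Fr}_v$ for an arithmetic Frobenius. The finite places in a set $S$ form the set $S_f$. We fix a prime $p$ and an isomorphism $\mathbb C\cong\mathbb C_p$.

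## 2 Euler systems for $\mathbb G_m$

### 2.1 Determinants

A triple $(K,S,T)$ is *admissible* if

- $K/k$ is finite and abelian;
- $S$ is a finite set of places containing $v_1,v_2$ and all ramified places;
- $T=\{\mathfrak t\}$, where the rational prime below $\mathfrak t$ does not divide $2pd_k$ and lies below no place of $S$.

Put $\delta_T=1-\mathrm N\mathfrak t\cdot\mathrm{Fr}_{\mathfrak t}^{-1}$ and $U_{K,S,T}=\mathbb Z_p\otimes\mathcal O_{K,S,T}^\times$. We recall some facts from [BKS, §§2–5] and [BBDS, §3].

There is a complex $C_{K,S,T}$ of $\mathbb Z_p[\mathcal G_K]$-modules, represented by a square matrix in degrees $0$ and $1$. It has $H^0=U_{K,S,T}$, and $H^1$ is an extension of $\mathbb Z_p\otimes X_{K,S}$ by $\mathbb Z_p\otimes\mathrm{Cl}_{K,S,T}$. Here $X_{K,S}$ is the group of degree zero divisors above $S$. The complex is compatible with passage to subfields. The determinants of these complexes have bases $\mathfrak z_{K,S,T}$ that are compatible as $K$, $S$ and $T$ vary, and we fix such bases.

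The zeta element is $\lambda_K\mathfrak z_{K,S,T}$, where $\lambda=(\lambda_K)_K\in\varprojlim\mathbb C_p[\mathcal G_K]^\times$. Kato's conjecture over a quotient order $\mathfrak A$ of $\mathbb Z[\mathcal G_K]$ says that, for every $p$, the image of $\lambda_K$ is a unit of $\mathbb Z_p\otimes\mathfrak A$.

The basis $\mathfrak z_{K,S,T}$ projects to an element $\theta^{\rm b}_{K,S,T}\in\mathbb Z_p[\mathcal G_K]$. If $v_1$ splits in $K$, it also projects to an element $z_{K,S,T}\in U_{K,S,T}$. The Stickelberger and Rubin–Stark elements are
$$\theta_{K,S,T}(0)=\lambda_K\theta^{\rm b}_{K,S,T},\qquad \varepsilon_{K,S,T}=\lambda_Kz_{K,S,T}.\tag{2.1}$$
All four elements are compatible with norms. They are multiplied by $1-\mathrm{Fr}_v^{-1}$ when $v$ is added to $S$. For $\chi\neq1$, the $\chi$-component of $z_{K,S,T}$ is non-zero exactly when $\chi$ is non-trivial on $G_v$ for every $v\in S\setminus\{v_1\}$.

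**Lemma 2.1.** *If $\chi'(\lambda)$ is integral for every $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$-conjugate $\chi'$ of $\chi$, then $\chi(\lambda)$ is a unit.*

*Proof.* By the analytic class number formula, $\prod_\psi\psi(\lambda_F)$ is a unit for every $F$, where $\psi$ runs over the characters of $\mathcal G_F$ (see [BBDS, §3.2]). Möbius inversion over the subfields of the cyclic extension cut out by $\chi$ shows that $\prod_{\chi'}\chi'(\lambda)$ is a unit. ∎

### 2.2 Selmer modules

Let $V$ be $\{v_1\}$ or $\emptyset$, and put $r=|V|$. Let $(K,S,T)$ be admissible with $K\in\Omega^V$. If $V=\emptyset$, assume that $c_1\ne c_2$ in $\mathcal G_K$. Put
$$R_K=\mathbb Z_p[\mathcal G_K]/(1+c_i: v_i\notin V).$$
Let $Y_\infty$ be the free $\mathbb Z_p$-module on the archimedean places of $K$. Since $S_f\neq\emptyset$, the map $H^1(C_{K,S,T})\to Y_\infty$ is onto. Write $\mathcal H$ for its kernel, and define
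$$\mathcal S=\mathcal H\otimes_{\mathbb Z_p[\mathcal G_K]}R_K,\qquad \mathfrak F=\mathfrak F_{K,S,T}=\mathrm{Fitt}^0_{R_K}(\mathcal S).$$

**Lemma 2.2.** *(a) The module $\mathcal S$ has a presentation with $d$ relations (rows) and $d-r$ generators (columns). Here $d$ can be bounded in terms of the number of generators of $H^1(C_{K,S,T})$.*

*(b) If $r=1$, then $(1-c_2)\mathfrak F=\{\phi(z_{K,S,T}):\phi\in\mathrm{Hom}_{\mathcal G_K}(U_{K,S,T},\mathbb Z_p[\mathcal G_K])\}$. In particular, if $\mu\in\mathbb Q_p\otimes R_K$ and $\mu z_{K,S,T}\in U_{K,S,T}$, then $\mu\mathfrak F\subseteq R_K$.*

*If $r=0$, then $\theta^{\rm b}_{K,S,T}=(1-c_1)(1-c_2)f$ for a generator $f$ of $\mathfrak F$.*

*(c) Fix $v_0\in S_f$. For a finite $R_K$-module $B$, the group $\mathrm{Hom}(\mathcal S,B)$ consists of the continuous cocycles $y:G_k\to B$, together with elements $b_v\in B$ for $v\in S_f$, such that*

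- *$y$ is unramified at the finite places outside $S\cup T$, and $y(c_1)=0$ if $r=1$;*
- *$y(g)=(g-1)b_v$ for all $v\in S_f$ and $g\in G_v$, and $b_{v_0}=0$.*

*Proof.* Represent $C_{K,S,T}$ by a map $P\to P$ of free modules of rank $d$. We may choose the basis $e_1,\dots,e_d$ of the target so that $e_i$ maps to a place above $v_i$ for $i=1,2$, and the other $e_i$ map to zero in $Y_\infty$. For $i=1,2$ the $i$-th column is then of the form $(1-c_i)a_i$. It is zero if $v_i\in V$.

The module $\mathcal H$ is generated by the $(1-c_i)e_i$ with $v_i\notin V$, together with $e_3,\dots,e_d$. Since $(1-c_i)\mathbb Z_p[\mathcal G_K]\cong\mathbb Z_p[\mathcal G_K]/(1+c_i)$, the module $\mathcal S$ is presented by the columns $a_i$ ($v_i\notin V$) and the last $d-2$ columns. This proves (a).

Up to a unit, $\theta^{\rm b}$ is the determinant of the original matrix. When $r=1$, the coordinates of $z$ in $P$ are, up to a unit and signs, the maximal minors of its last $d-1$ columns [BKS, §4]. Every $\phi$ extends to $P$, because $P/U_{K,S,T}$ is $\mathbb Z_p$-free. This proves (b).

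For (c), recall that $C_{K,S,T}$ is dual to compactly supported cohomology [BKS, Prop. 2.4]. So $H^1(C_{K,S,T})$ is the relative homology group $H_1(\Gamma,\{\Gamma_w\}_{w|S};\mathbb Z_p)$. Here $\Gamma$ is the Galois group of the maximal extension of $K$ unramified outside $S\cup T$, and the $\Gamma_w$ are decomposition groups. Therefore $\mathcal H$ is the quotient of $H_1(\Gamma,\{\Gamma_w\}_{w|S_f};\mathbb Z_p)$ by the complex conjugations at the real places of $K$. This last pair has $H_0=0$. So the equivariant maps from its $H_1$ to $B$ form the corresponding relative $H^1$ over $k$, and the normalisation $b_{v_0}=0$ removes coboundaries. ∎

By (c) there is a universal cocycle $y:G_k\to\mathcal S$. Its restriction to $G_K$ is a homomorphism $\alpha$, induced by the Artin map. Let $\mathcal E$ be the quotient of $R_K^d$ by the span of the columns in (a). For any $R_K$-algebra $\kappa$ that is a field,
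$$\dim_\kappa(\mathcal E\otimes\kappa)=\dim_\kappa(\mathcal S\otimes\kappa)+r.\tag{2.2}$$

For $M\geq1$ write $C/p^M$ for the derived reduction of $C=C_{K,S,T}$. There is a Kummer map $H^0(C/p^M)\to K^\times/p^M$, whose kernel is killed by $\delta_T$. Fix a primitive $p^M$-th root of unity. Each $h\in G_{K(\mu_{p^M})}$ then defines a $\mathcal G_K$-linear functional $H^0(C/p^M)\to(\mathbb Z/p^M)[\mathcal G_K]$. The target is self-injective, so this functional extends to $P/p^M$, uniquely modulo columns. We obtain a homomorphism
$$\beta:G_{K(\mu_{p^M})}\to\mathcal E/p^M.$$

Fix a finite set $S_1$ of finite places that generates the class group of $k$. Put
$$\mathcal K=k\bigl(\mu_{p^\infty},(\mathcal O_{k,S_1}^\times)^{1/p^\infty}\bigr),\qquad \mathcal N=\mathrm{Gal}(\overline{\mathbb Q}/k^{\rm ab}\mathcal K),$$
and let $\mathcal K_M$ be the analogue of $\mathcal K$ with $p^M$ in place of $p^\infty$.

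**Lemma 2.3.** *(a) Let $g_0\in G_k$ fix $\mu_{p^\infty}$, let $g_v\in G_v$ for $v\in S_f$, and put $e=\delta_T(g_0-1)^2\prod_v(g_v-1)$. Then $\alpha(\mathcal N)$ and $\beta(\mathcal N)$ are submodules of $\mathcal S$ and $\mathcal E/p^M$, and the quotients are killed by $e$.*

*(b) Let $\ell_1,\dots,\ell_n\notin S\cup T$ be primes not above $p$ that split completely in $K(\mu_{p^M})$. Define $\mathcal S^\sharp$ as in Lemma 2.2(c), but allowing ramification at the $\ell_i$. Then $\mathcal S^\sharp/p^M$ is presented by the matrix of $\mathcal S$ with $n$ further columns, which represent the $\beta(\mathrm{Fr}_{\ell_i})$.*

*Proof.* (a) Both images are stable under $G_k$, because $\mathcal N$ is normal. The element $g_0$ acts trivially by conjugation on $\mathrm{Gal}(k^{\rm ab}/K)$ and on $\mathrm{Gal}(k^{\rm ab}\mathcal K/k^{\rm ab})$, and it acts trivially on $\mu_{p^M}$. Hence $(g_0-1)^2$ kills the cokernel of $\mathcal N\to\mathbb Z_p\otimes\mathrm{Cl}_{K,S,T}$. By inflation–restriction it also kills the kernel of $K^\times/p^M\to\mathrm{Hom}(\mathcal N,\mu_{p^M})$.

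The quotient of $\mathcal H$ by the class group is $\mathbb Z_p\otimes X_{K,S_f}$, which is killed by $\prod_v(g_v-1)$. This gives the claim for $\alpha$. The claim for $\beta$ follows by duality over $(\mathbb Z/p^M)[\mathcal G_K]$.

(b) Use the exact triangle that enlarges $T$ by the $\ell_i$ [BBDS, §3.2]. Its third term is $\bigoplus_i(\mathcal O_K/\ell_i)^\times$. Modulo $p^M$, each summand is represented by the zero map on $(\mathbb Z/p^M)[\mathcal G_K]$, in degrees $-1$ and $0$. The induced map on $H^0(C/p^M)$ is reduction modulo $\ell_i$, which is the Kummer functional of $\mathrm{Fr}_{\ell_i}$. Taking the cone gives the claim. ∎

## 3 Stark units

### 3.1 Statement of the main result

The following result of Radchenko and Wheeler is quoted from [Zh, §1].

**Theorem 3.1** ([RW2]). *Let $K/k$ be finite and abelian with $v_1$ split. Let $S$ contain $v_1,v_2$ and the ramified places, with $|S|\ge3$. There is a unit $\eta\in\mathcal O_K^\times$, of absolute value $1$ at the places above $v_2$, with $\log|\sigma\eta|=-2\zeta_S'(0,\sigma)$ for all $\sigma\in\mathcal G_K$.*

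Thus $2\varepsilon_{K,S,T}=\delta_T\eta$. The theorem says nothing about the signs of the conjugates of $\eta$, or about its square root. We need both.

Let $\mathfrak f\ne(1)$ be an integral ideal. Let $\epsilon_{\mathfrak f}>1$ generate the totally positive units congruent to $1$ modulo $\mathfrak f$. Regard $c_1,c_2$ as narrow ray classes modulo $\mathfrak f$. For such a class $\mathfrak C$ put
$$Z'(\mathfrak C)=\tfrac12\bigl(\zeta'(0,\mathfrak C)+\zeta'(0,\mathfrak Cc_1)-\zeta'(0,\mathfrak Cc_2)-\zeta'(0,\mathfrak Cc_1c_2)\bigr),$$
$$u(\mathfrak C)=\exp\bigl(-Z'(\mathfrak C)-\pi i\,\zeta(0,\mathfrak C)\bigr).$$
By Chevalley's theorem [Ch] there is an ideal $\mathfrak f_0$ such that every unit congruent to $1$ modulo $\mathfrak f_0$ is the $24$-th power of a totally positive unit. If $\mathfrak f_0\mid\mathfrak f$, then $c_1,c_2$ generate a subgroup of order $4$ in the narrow ray class group.

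**Theorem 3.2.** *Suppose $\mathfrak f_0\mid\mathfrak f$, and let $L$ be the narrow ray class field modulo $\mathfrak f$. Then each $u(\mathfrak C)$ is a unit of $L$, and $\sigma_{\mathfrak D}u(\mathfrak C)=u(\mathfrak C\mathfrak D)$ for every class $\mathfrak D$, where $\sigma_{\mathfrak D}$ is the Artin symbol.*

For a unit $a$ of a field $K$ in which $v_1$ splits, put $\mathrm{sgn}(a)=\sum_{\sigma a<0}\sigma^{-1}\in\mathbb F_2[\mathcal G_K]$. We use the same notation for $S$-units.

**Corollary 3.3.** *In Theorem 3.2, let $K=L^{c_1}$, let $S$ consist of $v_1,v_2$ and the divisors of $\mathfrak f$, and let $(L,S,T)$ be admissible. Then $\varepsilon_{K,S,T}$ lies in $\mathcal O^\times_{K,S,T}$. If $\theta_{L,S,T}(0)=(1-c_1)x$ with $x\in\mathbb Z[\mathcal G_L]$, then $\mathrm{sgn}(\varepsilon_{K,S,T})$ is the image of $x$ in $\mathbb F_2[\mathcal G_K]$.*

*Proof.* Put $a=u(1)^{\delta_T}$. It is a unit congruent to $1$ modulo $\mathfrak t$. The $L$-series of totally even characters vanish to order at least $2$, so $Z'(\mathfrak C)=\zeta'_{K,S}(0,\sigma_{\mathfrak C})$. Theorem 3.2 gives
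$$\sigma a=\exp\bigl(-\zeta'_{K,S,T}(0,\sigma)-\pi i\,\zeta_{L,S,T}(0,\sigma)\bigr).$$
The numbers $\zeta_{L,S,T}(0,\sigma)$ are integers [DR]. So $a$ is real, lies in $K$, and has the stated signs. Finally $c_2a=a^{-1}$, so $a$ has absolute value $1$ above $v_2$. Hence $a=\varepsilon_{K,S,T}$. ∎

### 3.2 Finite quantum dilogarithms

Let $\epsilon>1$ be the $24$-th power of a totally positive unit, and put $N=\epsilon+\epsilon^{-1}-2$. Both $\sqrt\epsilon$ and $\sqrt N$ lie in $k$. For a fractional ideal $\mathfrak b$, the group $A_{\mathfrak b}=\mathfrak b/(\epsilon-1)\mathfrak b$ has order $N$. Put
$$\langle x\rangle_{\mathfrak b}=\pm\exp\Bigl(\pi i\,\frac{\mathrm N_{k/\mathbb Q}(x)\,(\epsilon-\epsilon^{-1})}{N\cdot\mathrm N\mathfrak b\cdot\sqrt{d_k}}\Bigr),$$
with sign $+$ exactly when $x\in2\mathfrak b$. This is the Gaussian of [RW1, §1], written without coordinates. It is an even function on $A_{\mathfrak b}$, and $\langle x;y\rangle=\langle x+y\rangle/\langle x\rangle\langle y\rangle$ is a perfect pairing.

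For $x\ne0$ in $A_{\mathfrak b}$, choose a totally positive $z\equiv x/(\epsilon^{-1}-1)\bmod\mathfrak b$. Put $\mathfrak f_x=\mathcal O_k\cap z^{-1}\mathfrak b$. Let $\mathfrak C_x$ be the class of $z\mathfrak f_x\mathfrak b^{-1}$ modulo $\mathfrak f_x$, and write $\epsilon=\epsilon_{\mathfrak f_x}^j$. Define
$$F^\pm_{\mathfrak b}(x)=u(\mathfrak C_x)^j\quad(x\neq0),\qquad F_{\mathfrak b}^\pm(0)=\epsilon^{\pm1/2}.$$

**Proposition 3.4.** *The functions $F^\pm=F^\pm_{\mathfrak b}$ satisfy*
$$F^+(x)F^-(-x)=\langle x\rangle^{-1},\tag{3.1}$$
$$\frac1{\sqrt N}\sum_x\langle x;y\rangle\frac{F^+(x)}{F^-(x+v)}=\frac{F^+(y+v)}{F^-(y)F^-(v)}\qquad((y,v)\ne(0,0)).\tag{3.2}$$

*Proof.* These equations are proved in [RW1, Th. 2] for values $\mu_\gamma\Phi_\gamma$ of the modular quantum dilogarithm. We check that these values are ours.

After scaling by a totally positive element, $\mathfrak b=\langle1,\omega\rangle$ with $0<\omega'<1<\omega$. Let $\omega_i=b_i-1/\omega_{i+1}$ be the periodic continued fraction of $\omega$. Multiplication by $\epsilon$ is given by a product $\gamma$ of matrices $\left(\begin{smallmatrix}b_i&-1\\1&0\end{smallmatrix}\right)$, taken over a multiple of $24$ periods. So the eta multiplier $\mu_\gamma=\exp(\pi i\sum(b_i-3)/12)$ equals $1$.

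Let $(x_i,y_i)\in(0,1]\times[0,1)$ be Shintani's coordinates of $z$, so that $y_{i+1}=1-x_i$. Put $z_i=x_i\omega_i+y_i$. By the product formula of [RW1, §2.2], applied as in [RW1, §2.3], the value of $\Phi_\gamma$ is the product of the values of Faddeev's function at $(z_i-1;\omega_i)$. Each factor is the positive double sine value at $(z_i;\omega_i)$ multiplied by
$$\exp\Bigl(-\pi i\bigl(B_1(x_i)B_1(y_i)+\tfrac12B_2(x_i)\omega_i+\tfrac12B_2(y_i)\omega_i^{-1}\bigr)\Bigr),$$
where $B_1,B_2$ are Bernoulli polynomials.

The double sine values multiply to $\exp(-jZ'(\mathfrak C_x))$, by the formula of Shintani and Yamamoto recalled in [RW1, §2.3]. Since $B_2(y_{i+1})=B_2(x_i)$, the brackets add up to $\sum_i\bigl(B_1(x_i)B_1(y_i)+\frac12b_iB_2(x_i)\bigr)$. This is $j\zeta(0,\mathfrak C_x)$ by Shintani's formula [Sh]. ∎

The next lemma shows that these equations leave no room for a change of phase.

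**Lemma 3.5.** *Let $F^\pm$ be as above. Let $s:A_{\mathfrak b}\to\mu_4$ satisfy $s(0)=1$. If $sF^\pm$ also satisfies (3.1) and (3.2), then $s=1$.*

*Proof.* Equation (3.1) gives $s(-x)=s(x)^{-1}$. Fix $v\neq0$ and put
$$f(x)=\frac{F^+(x)}{F^-(x+v)},\qquad g(x)=\frac{F^+(x+v)}{F^-(x)}.$$
Write $\hat f(y)=N^{-1/2}\sum_x\langle x;y\rangle f(x)$. Let $w(x)$ equal $\epsilon$ for $x\in\{0,-v\}$ and $1$ otherwise. Then $f(x)g(x)=w(x)$. Applying (3.2) with $v$ and with $-v$, and then (3.1), we get
$$\hat f(y)\hat g(-y)=\frac{F^+(y+v)}{F^-(y)F^-(v)}\cdot\frac{\langle v;y\rangle F^+(-y-v)}{F^-(-y)F^-(-v)}=w(y).$$

Let $\tilde f$ be the analogue of $f$ for $sF^\pm$. Plancherel's formula for the pair $(\tilde f,g)$ reads
$$\sum_x\frac{s(x)}{s(x+v)}w(x)=\sum_y\frac{s(y+v)}{s(y)s(v)}w(y).$$
Put $a=\sum_xs(x)/s(x+v)\in\mathbb Z[i]$. The equality becomes
$$a+2(\epsilon-1)s(v)^{-1}=s(v)^{-1}\bar a+2(\epsilon-1).$$
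If $s(v)\ne1$, this forces $\epsilon\in\mathbb Q(i)$, which is false. ∎

### 3.3 The proof of Theorem 3.2

Take $\epsilon=\epsilon_{\mathfrak f}$. Every class modulo $\mathfrak f$ is of the form $\mathfrak C_x$ with $j=1$. Indeed, take $\mathfrak b=\mathfrak f\mathfrak a^{-1}$ with $\mathfrak a$ an integral ideal in the class, and $z=1$.

For any modulus $\mathfrak f'\neq(1)$, the number $2Z'(\mathfrak C)$ is $0$, $2$ or $4$ times $\zeta'(0,\sigma_{\mathfrak C})$ for the ray class field modulo $\mathfrak f'v_2$. The multiple depends only on $\mathfrak f'$. So by Theorem 3.1 the numbers $|u(\mathfrak C)|^4$ are units, and
$$\sigma_{\mathfrak D}\bigl(|u(\mathfrak C)|^4\bigr)=|u(\mathfrak C\mathfrak D)|^4.\tag{3.3}$$
Since $\zeta(0,\mathfrak C)$ is rational, $u(\mathfrak C)$ is an algebraic unit.

We have $\mathfrak C_{-x}=\mathfrak C_xc_1c_2$. Multiplication by $c_1c_2$ negates $Z'$ and preserves $\zeta(0,\cdot)$. Hence $\overline{F_{\mathfrak b}(x)}=F_{\mathfrak b}(-x)^{-1}$ for $x\ne0$, and (3.1) gives
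$$|F_{\mathfrak b}(x)|^2=\langle x\rangle_{\mathfrak b}F_{\mathfrak b}(x)^2.\tag{3.4}$$

Let $\sigma\in G_k$. Choose an integral ideal $\mathfrak c$ prime to $2N$ whose Artin symbol agrees with $\sigma$ on the narrow ray class field modulo $2N$. This field contains $\mu_{2N}$ and the ray class fields of all the $\mathfrak f_x$. Inclusion identifies $A_{\mathfrak b}$ with $A_{\mathfrak b\mathfrak c^{-1}}$. It replaces $\mathfrak C_x$ by $\mathfrak C_x\mathfrak c$, and
$$\langle x\rangle_{\mathfrak b\mathfrak c^{-1}}=\langle x\rangle_{\mathfrak b}^{\mathrm N\mathfrak c}=\sigma\langle x\rangle_{\mathfrak b}.$$

As $\sigma$ fixes $\sqrt\epsilon$ and $\sqrt N$, the functions $\sigma F^\pm_{\mathfrak b}$ and $F^\pm_{\mathfrak b\mathfrak c^{-1}}$ satisfy the same equations and agree at $0$. By (3.3) and (3.4), their fourth powers agree. By Lemma 3.5 they are equal. Thus $\sigma u(\mathfrak C)=u(\mathfrak C\mathfrak c)$. The right-hand side depends only on $\sigma|_L$, and the theorem follows. ∎

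## 4 Horizontal Iwasawa theory

### 4.1 Statement of the main results

In both statements $S_0$ is a fixed finite set of places, and the triples are admissible and as in §2.2.

**Theorem 4.1.** *Let $V=\{v_1\}$ and $\mu\in\varprojlim_{K\in\Omega^V}\mathbb Q_p\otimes R_K$. Suppose that*

*(i) there is an integer $m\ge1$ with $m\mu_Kz_{K,S,T}\in U_{K,S,T}$ for all $(K,S,T)$;*

*(ii) $\mu_Kz_{K,S,T}\in U_{K,S,T}$ whenever $S_0\subseteq S$.*

*Then $\mu_K\in R_K$ for all $K$.*

**Theorem 4.2.** *Let $V=\emptyset$, $p=2$ and $\nu\in\varprojlim_KR_K/2$. If $\nu_K\mathfrak F_{K,S,T}=0$ in $R_K/2$ whenever $S_0\subseteq S$, then $\nu=0$.*

The hypotheses of Theorem 4.1 say that the denominator of $\mu$ is supported on the Selmer module. We shall pass to a limit of tamely ramified extensions in which this module has codimension two. There it cannot support a denominator.

### 4.2 Towers

Put $\tau=c_1c_2$. This element fixes all roots of unity, and it acts on $R_K$ as $-1$ when $V=\{v_1\}$.

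**Lemma 4.3.** *Let $\ell\ne\ell'$ be primes outside $S_1$ and not above $p$. In each of the following cases there is a character $\psi:G_k\to\mathbb Z/p^M$ that is totally ramified at the named primes and unramified at all other places, including $v_1$ and $v_2$.*

*(a) The prime $\ell$ splits completely in $\mathcal K_M$.*

*(b) The primes $\ell,\ell'$ have Frobenius elements that fix $\mu_{p^M}$ and agree on $\mathcal K_M$.*

*(c) The primes $\ell,\ell'$ have Frobenius elements that agree on $\mathcal K_M$ with $\tau$ and $\tau h$. Here, for a given $S_2\subseteq S_1$, the element $h$ fixes $k^{\rm ab}$ and is independent of $M$. In this case we can arrange that $\psi(\mathrm{Fr}_v)=c$ for $v\in S_2$ and $\psi(\mathrm{Fr}_v)=0$ for $v\in S_1\setminus S_2$, with $c$ a non-zero integer independent of $M$.*

*Proof.* The Kummer character of $\mathrm{Fr}_\ell$ is the restriction to $\mathcal O_{k,S_1}^\times$ of a surjection $\log_\ell:\mathcal O_\ell^\times\to\mathbb Z/p^M$. The set $S_1$ generates the class group. So by class field theory it is enough to give local characters whose sum vanishes on $\mathcal O^\times_{k,S_1}$.

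In (a) take $\log_\ell$, and in (b) take $\log_\ell-\log_{\ell'}$. For (c), Kummer theory shows that $\mathrm{Gal}(k^{\rm ab}\mathcal K/k^{\rm ab})$ is open in $\mathrm{Hom}(\mathcal O^\times_{k,S_1},\mathbb Z_p(1))$. Choose $h$ in this group corresponding to $c\sum_{v\in S_2}\mathrm{ord}_v$ for some $c\neq0$, and take $\log_\ell-\log_{\ell'}+c\sum_{v\in S_2}\mathrm{ord}_v$. ∎

Fix $(K,S,T)$ and a local, $\mathbb Z_p$-free quotient $R$ of $R_K$. A *tower* $\mathbf a$ consists, for each $M\ge1$, of characters $\psi_{j,M}$ as in Lemma 4.3, where $j$ runs over a fixed finite set. We require their ramified primes to be distinct, to lie outside $S$, and to have residue characteristic different from that of $\mathfrak t$.

Let $K_M$ be the compositum of $K$ with the fields they cut out. Let $S_M$ be the union of $S$ with their ramified primes. Put
$$\Lambda=R[[t_j]],\qquad R_M=\Lambda/\bigl((1+t_j)^{p^M}-1\bigr),\qquad \Xi_M(g)=g|_K\prod_j(1+t_j)^{\psi_{j,M}(g)}.$$
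The character $\Xi_M$ makes $R_M$ a quotient of $R_{K_M}$. Let $\mathcal S_M,\mathcal E_M,\mathfrak F_M$ be the base changes to $R_M$ of the objects of §2.2 for $(K_M,S_M,T)$. As $K_M/K$ is a $p$-extension and $|S_M|$ is constant, Nakayama's lemma bounds the integer $d$ of Lemma 2.2 independently of $M$.

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. Since $\Lambda$ is compact, every sequence $x_M\in R_M$ has a $\mathcal U$-limit in $\Lambda$. If $X_M$ are $R_M$-modules with boundedly many generators, we put
$$X=\varprojlim_n\ \lim_{\mathcal U}X_M/\mathfrak m_\Lambda^nX_M.$$
This operation is right exact and commutes with passage to quotients of $\Lambda$. It gives modules $\mathcal S(\mathbf a)$ and $\mathcal E(\mathbf a)$, described by the limit of the presentation matrices. The Fitting ideal $\mathfrak F(\mathbf a)$ of $\mathcal S(\mathbf a)$ is the set of limits of elements of the $\mathfrak F_M$. For a sequence $g=(g_M)$ in $G_k$ we write $\Xi(g)=\lim\Xi_M(g_M)$. We usually drop the index $M$ from primes and characters.

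Suppose that $\mathbf a'$ is obtained from $\mathbf a$ by adding characters. By Lemma 2.2(b), setting the new variables equal to zero maps $\mathfrak F'_M$ onto
$$\prod_{\ell\text{ new}}\bigl(1-\Xi_M(\mathrm{Fr}_\ell)^{-1}\bigr)\cdot\mathfrak F_M.\tag{4.1}$$

### 4.3 Killing the Selmer module

Let $\mathbf a$ be a tower with one character $\psi$, so that $\Lambda=R[[t]]$. Let $\mathfrak q$ be a height one prime of $\Lambda$, with residue field $\kappa$. Write $\xi$ for the reduction of $\Xi$ modulo $\mathfrak q$. We call $\mathfrak q$ *good* if the following conditions hold.

- **(G1)** For each finite place $v$ of $S_M$, fixed or varying with $M$, there is a sequence $g_v$ in $G_v$ with $\xi(g_v)\ne1$.
- **(G2)** $\xi(\delta_T)\ne0$.
- **(G3)** There is a sequence $g_0$ that fixes $\mu_{p^\infty}$, acts on $K$ as $\tau$, and has $\psi(g_0)\in\{0,1\}$ and $\xi(g_0)\neq1$.

**Proposition 4.4.** *Let $\mathfrak q$ be good. One can enlarge $\mathbf a$ to a tower $\mathbf a'$, with new characters $\psi_0,\dots,\psi_n$ and variables $t_0,\dots,t_n$, so that the following hold.*

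*(a) The character $\psi_0$ ramifies at two primes whose Frobenius on $K_M$ is $g_0$. For $i\geq1$, the character $\psi_i$ ramifies at one prime $\ell_i$, which splits in $K_M$ and has $\psi_0(\mathrm{Fr}_{\ell_i})=1$.*

*(b) Put $\Lambda'=\Lambda[[t_0,\dots,t_n]]$, $\mathfrak q'=(\mathfrak q,t_0,\dots,t_n)$ and $A=\Lambda'_{\mathfrak q'}/\mathfrak q\Lambda'_{\mathfrak q'}$. Then $\dim(\mathcal S(\mathbf a')\otimes A)\le n-r$.*

Note that $A$ is a regular local ring with parameters $t_0,\dots,t_n$ and residue field $\kappa$.

*Proof.* Write $\mathcal S_\kappa=\mathcal S(\mathbf a)\otimes\kappa$, and similarly $\mathcal E_\kappa$. Put $\rho=\dim\mathcal S_\kappa$ and $n=\rho+r$. By (2.2), $\dim\mathcal E_\kappa=n$.

*Step 1: choice of Galois elements.* The maps $\alpha$ and $\beta$ for the fields $K_M$ give, in the limit, homomorphisms from $\prod_M\mathcal N$ to $\mathcal S(\mathbf a)$ and $\mathcal E(\mathbf a)$. By Lemma 2.3(a) and (G1)–(G3), their images are $\Lambda$-submodules that span $\mathcal S_\kappa$ and $\mathcal E_\kappa$.

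The domain $\Lambda/\mathfrak q$ is infinite. So the preimage of a proper subspace of either space has infinite index in $\prod_M\mathcal N$. A group is not a finite union of subgroups of infinite index [Ne]. We can therefore choose $h_1,\dots,h_n\in\prod_M\mathcal N$, one after another, such that

- the $\beta(h_i)$ form a basis of $\mathcal E_\kappa$;
- any $\rho$ of the $\alpha(h_i)$ form a basis of $\mathcal S_\kappa$.

If $r=1$, there is then a relation $\sum_ic_i'\,\alpha(h_i)=0$ with every $c_i'\in\kappa^\times$.

*Step 2: choice of primes.* By the Cebotarev density theorem, choose $\ell_0,\ell_0'$ with Frobenius $g_0$ on $K_M\mathcal K_M$. Lemma 4.3(b) gives $\psi_0$. Let $\sigma_0$ be an inertia element at $\ell_0$ with $\psi_0(\sigma_0)=1$. It acts trivially on $K_M\mathcal K_M$, and on the finite extensions through which $\alpha$ and $\beta$ factor modulo $p^M$, since these are unramified at $\ell_0$.

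Choose $\ell_i$ with Frobenius $\sigma_0h_i$ on the compositum of all these fields and the field of $\psi_0$. Lemma 4.3(a) gives $\psi_i$, and (a) holds. Let $\sigma_i$ be an inertia element at $\ell_i$ with $\psi_i(\sigma_i)=1$.

*Step 3: a presentation.* Let $\mathcal S^\sharp$ be the limit of the modules defined like $\mathcal S'_M$, but with no condition on the cocycle at $\ell_1,\dots,\ell_n$ and no elements $b_{\ell_i}$.

We claim that $\mathcal S^\sharp\otimes\kappa\cong\mathcal S_\kappa$. The conditions at $\ell_0$ and $\ell_0'$ make no difference over $\kappa$, because $\xi(g_0)\ne1$. By Lemma 2.3(b), allowing ramification at the $\ell_i$ adds $n$ columns to the presentation. These are independent modulo the old columns, so the dimension is unchanged. The natural surjection $\mathcal S^\sharp\otimes\kappa\to\mathcal S_\kappa$ is therefore bijective. It sends $y(\sigma_i)$ to $0$ and $y(\mathrm{Fr}_{\ell_i})$ to $\alpha(h_i)$.

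Let $\mathfrak m$ be the maximal ideal of $A$, and put $X=\mathcal S(\mathbf a')\otimes A$. Let $X^\sharp\subseteq X$ be the image of $\mathcal S^\sharp\otimes A$. By Lemma 2.2(c), $X$ is generated by $X^\sharp$ and elements $b_1,\dots,b_n$ satisfying
$$y(\sigma_i)=t_ib_i,\qquad y(\mathrm{Fr}_{\ell_i})=a_ib_i.$$
Here $a_i\in\mathfrak m$ has linear part $\bar a_i=t_0+(\text{terms in }t_1,\dots,t_n)$.

By Nakayama's lemma the $y(\mathrm{Fr}_{\ell_i})$ generate $X^\sharp$. Hence $X^\sharp\subseteq\mathfrak mX$, and the $b_i$ generate $X$. The claim also shows that $y(\sigma_i)\in\mathfrak mX^\sharp$. If $r=1$, it shows in the same way that $\sum_ic_i'\,y(\mathrm{Fr}_{\ell_i})\in\mathfrak mX^\sharp$, after lifting the $c_i'$ to $A$. So the associated graded module of $X$ is a quotient of the $\kappa[t_0,\dots,t_n]$-module with generators $b_1,\dots,b_n$ and relations
$$t_ib_i=0\quad(1\le i\le n),\qquad\text{and, if }r=1,\qquad\sum_ic_i'\bar a_ib_i=0.$$

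This module is killed by $t_1\cdots t_n$, which proves (b) for $r=0$. If $r=1$, its Fitting ideal also contains $\bar a_i\prod_{j\ne i,\,j\geq1}t_j$ for each $i\ge1$. These polynomials have no common factor with $t_1\cdots t_n$, because every $\bar a_i$ involves $t_0$. So the support has codimension at least two. ∎

Now let $V=\{v_1\}$. Suppose that $\mu$ is as in Theorem 4.1, and that $m\mu_{K_M}z_{K_M,S_M,T}$ is integral in $\mathbf a$ and in all its enlargements. By Lemma 2.2(b) we can form the $\Lambda$-module
$$\Gamma(\mathbf a)=\bigl\{(\lim f_M,\ \lim m\mu_{K_M}f_M):f_M\in\mathfrak F_M\bigr\}\subseteq\Lambda^2.$$
Any two elements $(f,h)$ and $(f',h')$ of it satisfy $fh'=f'h$.

**Corollary 4.5.** *If $\mathfrak q$ is good, there is $x\in\Lambda_{\mathfrak q}$ with $h=xf$ for all $(f,h)\in\Gamma(\mathbf a)$.*

*Proof.* The ring $\Lambda'_{\mathfrak q'}$ is Cohen–Macaulay of dimension $n+2$. By Proposition 4.4(b), the module $\mathcal S(\mathbf a')_{\mathfrak q'}$ has dimension at most $n$. So $\mathfrak F(\mathbf a')_{\mathfrak q'}$ is the unit ideal or contains a regular sequence $f,f'$. In either case the relations $fh'=f'h$ give $x'\in\Lambda'_{\mathfrak q'}$ with $h=x'f$ on all of $\Gamma(\mathbf a')$.

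Set $t_1=\dots=t_n=0$, and then $t_0=0$. By (4.1) and Proposition 4.4(a), the Euler factors that appear are $1-(1+t_0)^{-1}$ at the first step. At the second step they are $2$ or $1+(1+t)^{-1}$. These are non-zero-divisors, so they can be cancelled at each step. We may take $x$ to be the image of $x'$. ∎

### 4.4 The proofs of Theorems 4.1 and 4.2

Fix $K$, a local factor $R$ of $R_K$ with maximal ideal $\mathfrak m_R$, and $S\supseteq S_0$. Choose distinct $T=\{\mathfrak t\}$ and $T'=\{\mathfrak t'\}$, each admissible for $(K,S)$. Take $S_1\supseteq S_f\cup T\cup T'$ and $S_2=S_f\cup T$. From now on all new primes are chosen to avoid the residue characteristics of $\mathfrak t$ and $\mathfrak t'$.

Let $\psi$ be given by Lemma 4.3(c), with $\ell$ and $\ell'$ both having Frobenius $\tau$ on $K$. This defines a tower $\mathbf a$. Multiplying $\tau$ by inertia at $\ell$, we can find $g_0$ as in (G3) with either prescribed value of $\psi(g_0)$.

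The prime $\mathfrak q_0=\mathfrak m_R\Lambda$ is good. Indeed, $\psi$ takes a fixed non-zero value on $G_v$ for each $v\in S_f\cup T\cup\{\ell,\ell'\}$, and we may take $\psi(g_0)=1$.

*Proof of Theorem 4.2.* Apply Proposition 4.4 to $\mathfrak q_0$. It gives $f\in\mathfrak F(\mathbf a')$ with $f\notin\mathfrak m_R\Lambda'$. The ring $R/2$ is Artinian and local, so $f$ is a non-zero-divisor in $\Lambda'/2$. The elements $\nu_{K'_M}$ have a limit in $\Lambda'/2$, and this limit kills $f$. So the limit is zero. Its constant term is the $R$-component of $\nu_K$. ∎

*Proof of Theorem 4.1.* By (ii) and Corollary 4.5, applied with $m=1$, there is $x\in\Lambda_{\mathfrak q_0}$ with $h=xf$ on $\Gamma(\mathbf a)$.

Let $\chi$ be a character of $\mathcal G_K$ that factors through $R$. Let $K_\chi$ be the field it cuts out, and let $S_\chi$ consist of $v_1,v_2$ and the primes where $\chi$ ramifies. The same $\psi$ defines a tower $\mathbf a_\chi$ over $(K_\chi,S_\chi,T')$, with coefficient ring $\mathbb Z_p[\chi]$. If $S_\chi$ has no finite place, this causes no difficulty, since $\ell,\ell'\in S_M$.

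Every height one prime $\mathfrak q\not\ni p$ of $\Lambda_\chi=\mathbb Z_p[\chi][[t]]$ is good for $\mathbf a_\chi$:

- At the finite places of $S_\chi$, the character $\chi$ ramifies and $\psi$ does not.
- At $\ell$ and $\ell'$, either $t\notin\mathfrak q$ and $\xi$ ramifies, or $t\in\mathfrak q$ and $\xi(\mathrm{Fr})=-1$.
- We have $\xi(\delta_{T'})=1-\mathrm N\mathfrak t'\chi(\mathrm{Fr}_{\mathfrak t'})^{-1}\ne0$.
- Taking $\psi(g_0)=0$ gives $\xi(g_0)=-1$.

At $t=0$, the ideal $\mathfrak F(\mathbf a_\chi)$ specialises to a non-zero ideal. This is because the $\chi$-component of $z_{K_\chi,S_\chi,T'}$ is non-zero, and the Euler factors at $\ell$ and $\ell'$ equal $2$. By (i) and Corollary 4.5, there is therefore $x_\chi\in\Lambda_\chi[1/p]$ with $h=x_\chi f$ on $\Gamma(\mathbf a_\chi)$. Setting $t=0$ gives $x_\chi(0)=m\chi(\mu)$.

The ideal $\chi(\mathfrak F(\mathbf a))$ is also non-zero. It equals the ideal for $(K_\chi,S_\chi,T)$ times the Euler factors $1-\chi(\mathrm{Fr}_v)^{-1}(1+t)^{-c}$ for $v\in S\setminus S_\chi$, and these do not vanish. For $(f,h)\in\Gamma(\mathbf a)$ and $(f',h')\in\Gamma(\mathbf a_\chi)$ we have $m\chi(h)f'=h'\chi(f)$. Hence $m\chi(x)=x_\chi$.

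It follows that $x\in\prod_\chi\Lambda_\chi[1/p]=\Lambda[1/p]$, where $\chi$ runs over $\mathbb Q_p$-conjugacy classes. But $x\in\Lambda_{\mathfrak q_0}$, and $\mathfrak q_0$ is the only associated prime of $\Lambda/p$. So $x\in\Lambda$. Finally, $\chi(x(0))=\chi(\mu)$ for every $\chi$. Thus the $R$-component of $\mu_K$ is $x(0)\in R$. ∎

## 5 Tamagawa numbers and scarcity

### 5.1 The proof of Theorem A

We may enlarge $K$ to a narrow ray class field $L$ whose modulus is divisible by $\mathfrak f_0$. Put $G=\mathcal G_L$ and $H=\langle c_1,c_2\rangle\cong(\mathbb Z/2)^2$. For signs $a,b$ put $R^{ab}=\mathbb Z_p[G]/(c_1-a,\,c_2-b)$. Let $\lambda^{ab}$ be the corresponding component of $\lambda$.

*Each signature separately.* The main theorem of [DKS] is Kato's conjecture over $\mathbb Z[\mathcal G]/(1+c)$ for abelian CM extensions of totally real fields, where $c$ is complex conjugation. Applied to $L^{c_1c_2}$, it gives $\lambda^{--}\in R^{--}$.

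By (2.1) and Theorem 3.1, $\lambda^{+-}$ has coefficients in $\mathbb Q_p$. It satisfies hypothesis (i) of Theorem 4.1 with $m=2$. Taking norms in Corollary 3.3 shows that it satisfies (ii), with $S_0$ the set of divisors of $\mathfrak f_0$. Hence $\lambda^{+-}\in R^{+-}$. Exchanging $v_1$ and $v_2$ gives $\lambda^{-+}\in R^{-+}$.

*Gluing.* The three non-trivial characters of $H$ map $\mathbb Z[H]$ onto the triples of integers that are congruent modulo $2$. As $\mathbb Z[G]$ is free over $\mathbb Z[H]$, the ring $\mathbb Z_p\otimes\mathfrak A_L$ consists of the triples in $R^{+-}\times R^{-+}\times R^{--}$ with the same image in $(\mathbb Z_p/2)[G/H]$. For odd $p$ this is no condition, so let $p=2$.

Put $\nu=\lambda^{+-}-\lambda^{--}\bmod2$. As $L$ varies, this is a compatible family of elements of $\mathbb F_2[G/H]=R^{--}/2$. Let $K=L^{c_1}$, and let $S,T$ be as in Corollary 3.3. Write $\theta^{\rm b}_{L,S,T}=(1-c_1)(1-c_2)f$, as in Lemma 2.2(b).

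The projections of any basis of the determinant satisfy the Mazur–Rubin–Sano congruences [BKS, proof of Th. 5.16], as is also used in [BBDS, §3.3]. For the extension $L/K$ and the place $v_1$, the reciprocity map is the sign, and the congruence reads
$$\mathrm{sgn}(z_{K,S,T})=(1+c_2)f\quad\text{in }\mathbb F_2[\mathcal G_K].$$
By (2.1) we get $\mathrm{sgn}(\varepsilon_{K,S,T})=(1+c_2)\lambda^{+-}f$. On the other hand, Corollary 3.3 and (2.1) give $\mathrm{sgn}(\varepsilon_{K,S,T})=(1+c_2)\lambda^{--}f$.

So $\nu f=0$ in $\mathbb F_2[G/H]$. By projection, the same holds for every triple with $S_0\subseteq S$. Theorem 4.2 now gives $\nu=0$. By symmetry $\lambda^{-+}\equiv\lambda^{--}$ as well.

We have shown that, for every $p$, the image of $\lambda_L$ lies in $\mathbb Z_p\otimes\mathfrak A_L$. By Lemma 2.1 its value at each character of $\mathfrak A_L$ is a unit. So it is a unit of $\mathbb Z_p\otimes\mathfrak A_L$. ∎

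### 5.2 The proof of Theorem B

(a) We may take $V=\{v_1\}$. By Theorem A, for each $p$ the system $\varepsilon_k$ agrees on $\Omega^V$ with the projection of an element of the inverse limit of the determinants. So it is integral and satisfies the congruence conditions [BBDS, §3.3]. Its extension by zero to the other signatures is a symmetric congruence system, as explained in (b) below.

Now let $(c_K)_K$ be any $\mathbb Z_\Sigma$-integral Euler system on $\Omega^V$. By [BBDS, §2.1], the $\chi$-component of $c_K$ vanishes whenever that of $\varepsilon_{K/k}$ does. In the remaining cases both components lie in the same one-dimensional space. By the distribution relations, their ratio depends only on $\chi$. Hence $c_K=\mu_K\varepsilon_{K/k}$ for a compatible family $\mu_K\in\mathbb Q[\mathcal G_K]/(1+c_2)$.

For $p\notin\Sigma$, apply Theorem 4.1 to $\mu\lambda^{+-}$ with $m=1$. Since $\lambda^{+-}$ is a unit, we obtain $\mu_K\in\mathbb Z_\Sigma[\mathcal G_K]/(1+c_2)$. The ideals $(1-c_1,1+c_2)$ have surjective transition maps, so $\mu$ lifts to $\mathbb Z_\Sigma[[G_k^{\rm ab}]]$. This proves both assertions.

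(b) Let $v$ be a real place of $k$, and let $V$ be the set of all other archimedean places. It is non-empty because $k\neq\mathbb Q$.

Given an integral Euler system, replace its components outside $\Omega^V$ by zero. The result is again an integral Euler system. Indeed, a distribution relation between fields of different signatures has a vanishing archimedean Euler factor, so it only asserts that a norm is zero. The result is symmetric, with initial value $0$. It is a congruence system if the original system was, since the congruences involve only fields of the same signature.

Suppose that the Scarcity Conjecture holds for $(\mathcal X,\emptyset)$. Then $\varepsilon_k|_{\mathcal X}$ comes from a symmetric system and from a congruence system. By the previous paragraph, so does its truncation to $\Omega^V$. The truncation is therefore $q\varepsilon_k|_{\mathcal X}$ for some $q\in\mathbb Z[[G_k^{\rm ab}]]$.

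By weak approximation, choose quadratic characters $\chi$ and $\chi'$, both ramified at some finite place. Let $\chi$ ramify at $v$ and at no other archimedean place, and let $\chi'$ ramify at none. In the field cut out by either character, the corresponding component of $\varepsilon_k$ is non-zero. Hence $\chi(q)=1$ and $\chi'(q)=0$. This is impossible, because $\chi(q)\equiv\chi'(q)\pmod2$. ∎

## References

[BB] D. Bullach, D. Burns, *On Euler systems and Nekovář–Selmer complexes*, arXiv:2509.13894.

[BBDS] D. Bullach, D. Burns, A. Daoud, S. Seo, *Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems*, arXiv:2111.14689.

[BG] D. Burns, C. Greither, *On the equivariant Tamagawa number conjecture for Tate motives*, Invent. Math. 153 (2003).

[BH] D. Bullach, M. Hofer, *The equivariant Tamagawa number conjecture for abelian extensions of imaginary quadratic fields*, Doc. Math. 28 (2023).

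[BKS] D. Burns, M. Kurihara, T. Sano, *On zeta elements for $\mathbb G_m$*, Doc. Math. 21 (2016).

[Ch] C. Chevalley, *Deux théorèmes d'arithmétique*, J. Math. Soc. Japan 3 (1951).

[DKS] S. Dasgupta, M. Kakde, J. Silliman, arXiv:2312.09849.

[DR] P. Deligne, K. Ribet, *Values of abelian $L$-functions at negative integers over totally real fields*, Invent. Math. 59 (1980).

[Fl] M. Flach, *On the cyclotomic main conjecture for the prime 2*, J. reine angew. Math. 661 (2011).

[Gr] B. Gross, *On the values of abelian $L$-functions at $s=0$*, J. Fac. Sci. Univ. Tokyo 35 (1988).

[Ko] G. Kopp, *The Shintani–Faddeev modular cocycle: Stark units from $q$-Pochhammer ratios*, arXiv:2411.06763.

[Ne] B. H. Neumann, *Groups covered by permutable subsets*, J. London Math. Soc. 29 (1954).

[RW1] D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892.

[RW2] D. Radchenko, C. Wheeler, 2026, proof of assertions (1) and (2) of the rank one abelian Stark conjecture over real quadratic fields, as cited in [Zh, §1, footnote 1].

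[Sh] T. Shintani, *On evaluation of zeta functions of totally real algebraic number fields at non-positive integers*, J. Fac. Sci. Univ. Tokyo 23 (1976).

[SK] R. Sakamoto, M. Kurihara, *Rigidity of Euler systems*, arXiv:2612.45767.

[Sw] N. Sweeting, *Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory*, arXiv:2012.11771.

[Zh] R. Zhang, *Stark units and cyclotomic Iwasawa theory over complex cubic fields*, arXiv:2611.33349.
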